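\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{assum}{Assumption}
\newcommand{\LL}{\langle}
\newcommand{\RR}{\rangle}
\newcommand{\ud}{\mathrm d}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\begin{document}

\title[From static to dynamical large deviations]{Convergence analysis for minimum actions of log-concave diffusions: from static to dynamical large deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a diffusion whose dimension grows as its noise intensity decreases, the Freidlin--Wentzell action functional is expected to involve the macroscopic free energy in place of the microscopic potential. In this paper, we prove this for arbitrary convex potentials. The main result shows that a large deviations principle (LDP) for the Gibbs measures, with a good rate function, implies the sample path LDP for the dynamics. No smoothness, uniform convexity or bound on the dimension is required. The proof compares a stochastic control problem and its limit with one finite difference action functional. As applications, we obtain the full dynamical LDP for Dyson Brownian motion at every temperature, the full-rank asymptotics of multivariate Bessel functions at high temperature, and the dynamical LDP for gradient interfaces with degenerate convex potentials.
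\end{abstract}

\maketitle

\section{Introduction}\label{Sec1}
Many models of statistical mechanics are diffusions with a large number of degrees of freedom. Eigenvalues of random matrices and heights of random interfaces are two examples. Their macroscopic evolution is deterministic with high probability, and one wants to know how unlikely any other evolution is. After rescaling, such models take the form of the stochastic differential equation (SDE)
\begin{align}\label{SDE}
\ud X^n(t)+\partial V_n(X^n(t))\,\ud t\ni b(X^n(t))\,\ud t+\sqrt{2\epsilon_n}\,\ud W^n(t),\qquad X^n(0)=x_n .
\end{align}
Here $W^n$ is a standard Brownian motion in a finite dimensional subspace $H_n$ of a Hilbert space $H$, the drift $b$ is Lipschitz, and $\epsilon_n\to0$. The potential $V_n$ is convex. It may be singular, degenerate or infinite, and $\partial V_n$ denotes its subdifferential.

If $H_n$ and $V_n$ are fixed, the large deviations of \eqref{SDE} belong to Freidlin--Wentzell (F-W) theory. In the models above, however, $\epsilon_n\dim H_n$ need not tend to zero. The noise is then small in each direction but not in norm, and it changes the effective drift. Suppose that the Gibbs measures $m_n\propto e^{-V_n/\epsilon_n}\ud x$ satisfy a large deviations principle (LDP) with rate function $F$. This free energy contains an entropic part and is in general not the limit of $V_n$. If $x_n\to x$, the expected action functional is
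\begin{align}\label{ST}
S_T(\varphi)=\inf\Big\{\frac14\int_0^T\|u\|^2\ud t:\ \varphi'+\partial F(\varphi)\ni b(\varphi)+u,\ \varphi(0)=x\Big\}.
\end{align}
To confirm this, one has to show for bounded Lipschitz functionals $\Phi$ that the value of
$$\text{Problem I}:\quad \Lambda_n(\Phi)=-\epsilon_n\ln\E\,e^{-\Phi(X^n)/\epsilon_n},$$
which is the minimum of a stochastic control problem, converges to the value of
$$\text{Problem II}:\quad M(\Phi)=\inf_\varphi\{\Phi(\varphi)+S_T(\varphi)\}.$$

Since the works \cite{DG,DV}, this has been done model by model, and it has remained incomplete for two basic convex models. The first is Dyson Brownian motion with $n$ particles and inverse temperature $\beta$. For fixed $\beta\ge1$, the LDP follows from \cite{CDG,GZ}; see also \cite{GH,HM}. It yields Matytsin's formula \cite{Ma} for spherical integrals, whose numerical solution is studied in \cite{MM}. At high temperature, $\beta\asymp1/n$, one obtains the system of C\'epa and L\'epingle \cite{CL}, in which particles collide and the noise survives in the limit. For this system Fontbona \cite{Fo} proved the upper bound, and obtained lower bounds for regular paths in the case of a linear drift. We are not aware of a proof of the full LDP. The high temperature asymptotics of the associated Bessel functions are known when one argument has bounded rank \cite{MP,BCG}.

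The second model is the $\nabla\phi$ interface. Its hydrodynamic limit \cite{FS} and its dynamical LDP \cite{FN} were proved for potentials with $0<c\le U''\le C$. The hydrodynamic limit was extended in \cite{Da} to degenerate potentials whose second derivative grows like a power. The static LDP holds for much more general convex potentials \cite{Sh}, but to our knowledge the dynamical LDP has not been obtained without uniform convexity.

Three general results are close to our question. Ambrosio, Savar\'e and Zambotti \cite{ASZ} showed that weak convergence of log-concave measures implies weak convergence of the associated diffusions. Fathi \cite{Fa} reduced dynamical LDPs for gradient diffusions to a $\Gamma$-convergence problem, which then has to be solved for each model. Ambrosio, Baradat and Brenier \cite{ABB} proved that deterministic actions of type \eqref{ST} are stable under Mosco convergence of the potentials.

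In this paper, we derive the dynamical LDP from static information alone. We follow the approach of Hong, Jin and Sheng \cite{HJS} to minimum action methods, whose convergence order was recently sharpened in \cite{Jin}. They regard a finite difference action as a functional on the continuous path space. Equi-coerciveness then confines all minimizers to one bounded set, and the error between the minimums is at most the uniform error on that set. We apply this argument to Problems I and II, treating $b$ as part of the control. The link between the two problems is the finite difference action
\begin{align}\label{STh}
\hat S_{T,h}(\zeta)=\frac14\int_0^T\big\|\zeta'(t)+\nabla F_h(\zeta(\hat t))\big\|^2\ud t,\qquad \hat t=h\lfloor t/h\rfloor,
\end{align}
where $F_h$ is the Moreau envelope of $F$.

The difficulty is that $\partial V_n$ is not close to $\partial F$, so the uniform error cannot be estimated by subtracting the drifts. We use instead the fact that one step of the scheme is a static quantity: the point $y-h\nabla F_h(y)$ is where $m_n$ concentrates after multiplication by a Gaussian weight centered at $y$. On each time step we run the stationary diffusion of this weighted measure with the same Brownian motion as \eqref{SDE}. The noise cancels, and the terms containing $\partial V_n$ have a sign. Comparison with stationary solutions comes from the theory of monotone operators \cite{Br}, synchronous couplings are used for the two models in \cite{FS,GH}, and the weighted measures appear in the proximal sampler \cite{LST}.

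Theorem \ref{main} shows that $\Lambda_n(\Phi)\to M(\Phi)$ under two static estimates, with constants independent of the dimension. Theorem \ref{LDP} deduces that a static LDP with a good rate function always implies the dynamical one. Theorem \ref{Dyson} gives the full LDP for Dyson Brownian motion at all temperatures, Corollary \ref{Bessel} gives the corresponding extension of Matytsin's formula, and Corollary \ref{interface} treats interfaces.

The paper proceeds as follows. Section \ref{Sec2} establishes the a priori bounds for the three action functionals. Section \ref{Sec3} contains the convergence analysis. The applications are given in Section \ref{Sec4}, and Section \ref{Sec5} discusses what remains open.

\section{Equi-coerciveness of action functionals}\label{Sec2}
In this section, we restrict Problems I and II to bounded controls and analyze the scheme behind \eqref{STh}. We first fix the notation. Let $H$ be a separable real Hilbert space with norm $\|\cdot\|$ and closed balls $B_R$ centered at $0$. Fix $T>0$ and equip $\mathbf C([0,T];H)$ with the supremum norm $\|\cdot\|_0$. Relative entropy is denoted by $\KL$. For a proper, convex and lower semicontinuous function $F$, put $D(F)=\{F<\infty\}$ and
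$$F_h(y)=\min_{z\in H}\Big\{F(z)+\frac{\|z-y\|^2}{2h}\Big\},\qquad h>0,$$
and let $J_hy$ be the minimizer. Recall that $J_h$ is $1$-Lipschitz, that $F_h\uparrow F$ as $h\downarrow0$, and that $\nabla F_h(y)=(y-J_hy)/h$ belongs to $\partial F(J_hy)$ and is $1/h$-Lipschitz in $y$. The following conditions are in force throughout.

\begin{assum}\label{A1}
The subspaces $H_n$ are finite dimensional, and their orthogonal projections $\Pi_n$ converge strongly to the identity. The function $V_n:H_n\to(-\infty,\infty]$ is convex and lower semicontinuous, $0<\int_{H_n}e^{-V_n/\epsilon_n}\ud x<\infty$, and $m_n$ is the corresponding probability measure. The map $b:H\to H$ is $L$-Lipschitz and $b(H_n)\subseteq H_n$. The function $F:H\to[0,\infty]$ is proper, convex and lower semicontinuous. The initial values satisfy $x_n\in\overline{D(V_n)}$ and $x\in\overline{D(F)}$.
\end{assum}

Since $F\ge0$, we have
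\begin{align}\label{res}
\|y-J_hy\|^2\le2hF_h(y).
\end{align}
We often write $\epsilon$ and $W$ for $\epsilon_n$ and $W^n$.

\subsection{The stochastic and the limiting problems}
We use the following known facts. See \cite{Ce} and \cite[Chapter 4]{PR} for (1), and \cite[Chapter III]{Br} for (2).

\begin{pro}\label{facts}
\begin{itemize}
\item[(1)] For every initial value in $\overline{D(V_n)}$ and every continuous path $\omega$ in $H_n$, the inclusion $\ud X+\partial V_n(X)\ud t\ni\ud\omega$ has a unique continuous solution, which depends measurably on the data. If two driving paths satisfy $\ud\omega-\ud\tilde\omega=f\,\ud t$, then the difference $D=X-\tilde X$ of the solutions satisfies, for $s\le t$,
\begin{align}
\tfrac12\|D(t)\|^2&\le\tfrac12\|D(s)\|^2+\int_s^t\LL f,D\RR\,\ud r,\label{mon1}\\
\|D(t)\|&\le\|D(s)\|+\int_s^t\|f\|\,\ud r.\label{mon2}
\end{align}
A Lipschitz drift may be added. If $\omega=\sqrt{2\epsilon}W$, the solution is the limit in law of the solutions obtained by replacing $V_n$ with its Moreau envelopes.
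\item[(2)] For $v\in\mathbf L^2(0,T;H)$, the inclusion $\psi'+\partial F(\psi)\ni v$, $\psi(0)=x$, has a unique solution $\psi^v\in\mathbf C([0,T];H)$ that is locally $\mathbf H^1$ on $(0,T]$. The estimates \eqref{mon1} and \eqref{mon2} hold, and $\frac{\ud}{\ud t}F(\psi)=\LL v-\psi',\psi'\RR$ a.e. The quantity $\int_0^Tt\|\psi'\|^2\ud t+\sup_{t>0}tF(\psi(t))$ is bounded when $v$ ranges over a bounded set. If $x\in D(F)$, then $\int_0^T\|\psi'\|^2\ud t\le2F(x)+\int_0^T\|v\|^2\ud t$. Existence and uniqueness persist when a Lipschitz drift is added.
\end{itemize}
\end{pro}

Let $X^{n,u}$ solve \eqref{SDE} with the additional drift $u$, and let $\varphi^u$ solve the inclusion in \eqref{ST}. The Bou\'e--Dupuis formula \cite{BD} states that for bounded measurable $\Phi$,
\begin{align}\label{BD}
\Lambda_n(\Phi)=\inf_u\E\Big[\Phi(X^{n,u})+\frac14\int_0^T\|u\|^2\ud t\Big].
\end{align}
The infimum runs over \emph{controls}, by which we mean square integrable $H_n$-valued processes that are progressively measurable for the filtration of $W$. We also introduce the Galerkin version of Problem II,
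\begin{align}\label{Mn}
M_n(\Phi)=\inf_{u\in\mathbf L^2(0,T;H_n)}\Big\{\Phi(\varphi^u)+\frac14\int_0^T\|u\|^2\ud t\Big\}.
\end{align}

\begin{lem}\label{coer}
Let $\Phi$ be bounded and Lipschitz, and put $A_\Phi=2e^{LT}\operatorname{Lip}(\Phi)$. The infimums in \eqref{BD} and \eqref{Mn} may be restricted to those $u$ with $\|u(t)\|\le A_\Phi$ for all $t$. Moreover, $M_n(\Phi)\to M(\Phi)$.
\end{lem}
\begin{proof}
By \eqref{mon2} and the Gronwall inequality,
$$\|X^{n,u}-X^{n,\tilde u}\|_0\vee\|\varphi^u-\varphi^{\tilde u}\|_0\le e^{LT}\int_0^T\|u-\tilde u\|\,\ud t.$$
Let $\tilde u(t)$ be the radial projection of $u(t)$ onto $B_{A_\Phi}$. Then $\frac14(\|u\|^2-\|\tilde u\|^2)\ge\frac12A_\Phi\|u-\tilde u\|$, so replacing $u$ by $\tilde u$ does not increase either cost. Finally, $M_n(\Phi)\ge M(\Phi)$, and the choice $\tilde u=\Pi_nu$ gives $\limsup_nM_n(\Phi)\le M(\Phi)$.
\end{proof}

For $y\in H$ and $h>0$, define
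$$f_n(y,h)=-\epsilon\ln\int e^{-\frac{\|\xi-y\|^2}{2h\epsilon}}m_n(\ud\xi),\qquad Q_y(\ud\xi)=e^{\frac{f_n(y,h)}\epsilon-\frac{\|\xi-y\|^2}{2h\epsilon}}m_n(\ud\xi).$$
The measure $Q_y$ is a probability measure, and
\begin{align}\label{proj}
Q_y=Q_{\Pi_ny},\qquad f_n(y,h)=f_n(\Pi_ny,h)+\frac{\dist(y,H_n)^2}{2h}.
\end{align}
The next estimate uses the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}.

\begin{lem}\label{stat}
The measure $m_n$ is invariant for \eqref{SDE} with $b=0$. If $Z(0)$ has law $Q_y$, is independent of $W$, and
\begin{align}\label{Z}
\ud Z+\partial V_n(Z)\,\ud t\ni h^{-1}(\Pi_ny-Z)\,\ud t+\sqrt{2\epsilon}\,\ud W,
\end{align}
then for every $z\in H$,
$$\Big(\E\sup_{t\le h}\|Z(t)-z\|^2\Big)^{1/2}\le\Big(\int\|\xi-z\|^2Q_y(\ud\xi)\Big)^{1/2}+3\sqrt{2\epsilon h}.$$
\end{lem}
\begin{proof}
When $V_n$ is replaced by its Moreau envelopes, the corresponding measures converge to $m_n$ and $Q_y$ in total variation. By Proposition \ref{facts}(1) and the Fatou lemma, we may therefore assume that $\nabla V_n$ is Lipschitz. Both measures are then reversible for their equations.

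Let $g$ be smooth and $1$-Lipschitz. Apply the It\^o formula to $g(Z(\cdot))$ and to $g(Z(h-\cdot))$, and subtract. The drift terms cancel, leaving
$$2\big(g(Z(t))-g(Z(0))\big)=N(t)+\hat N(h-t)-\hat N(h).$$
Here $N$ and $\hat N$ are martingales, each in its own filtration, with quadratic variation at most $2\epsilon h$. By the Doob inequality, the $\mathbf L^2$-norm of $\sup_{t\le h}|g(Z(t))-g(Z(0))|$ is at most $3\sqrt{2\epsilon h}$. It remains to approximate $\|\cdot-z\|$ uniformly by such functions $g$.
\end{proof}

\subsection{The finite difference action}
Let $h=T/\ell\le1$ with $\ell\in\mathbb N$, and $t_k=kh$. In this subsection, $x\in D(F)$ and $\|v(t)\|\le A$ for all $t$. Constants $C$ depend only on $T$, $A$, $\|x\|$ and $F(x)$. Let $\zeta^v$ solve $\zeta'(t)+\nabla F_h(\zeta(\hat t))=v(t)$ with $\zeta(0)=x$, so that $\hat S_{T,h}(\zeta^v)=\frac14\int_0^T\|v\|^2\ud t$. Put
$$y_k=\zeta^v(t_k),\qquad z_k=J_hy_k,\qquad w_k=\nabla F_h(y_k),\qquad v_k=\frac1h\int_{t_k}^{t_{k+1}}v\,\ud t.$$
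The scheme then reads
\begin{align}\label{scheme}
z_k=y_k-hw_k,\qquad y_{k+1}=z_k+hv_k.
\end{align}

\begin{lem}\label{FDcoer}
We have $h\sum_{k<\ell}\|w_k\|^2\le2F(x)+A^2T$. In particular, $\|\zeta^v\|_0\le C$, and
\begin{align}\label{step}
\sup_{t\in[t_k,t_{k+1}]}\|\zeta^v(t)-z_k\|\le h(A+\|w_k\|)\le Ch^{1/2}.
\end{align}
\end{lem}
\begin{proof}
Since $\nabla F_h$ is $1/h$-Lipschitz,
$$F_h(y_{k+1})-F_h(y_k)\le h\LL w_k,v_k-w_k\RR+\frac h2\|v_k-w_k\|^2=\frac h2\big(\|v_k\|^2-\|w_k\|^2\big).$$
Summing over $k$ and using $0\le F_h\le F$ gives the first claim. The others follow from $(\zeta^v)'=v-w_k$ on $(t_k,t_{k+1})$.
\end{proof}

For a continuous path $\chi$, define its oscillation and its defect on the $k$th step by
\begin{align*}
o_k&=\sup_{t\in[t_k,t_{k+1}]}\|\chi(t)-\chi(t_k)\|,\\
\eta_k&=\tfrac12\|\chi(t_{k+1})-z_k\|^2-\tfrac12\|\chi(t_k)-z_k\|^2-\int_{t_k}^{t_{k+1}}\LL v-w_k,\chi-z_k\RR\,\ud t.
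\end{align*}

\begin{lem}\label{onestep}
For every continuous $\chi$, the numbers $a_k=\frac12\|\chi(t_k)-y_k\|^2$ satisfy
\begin{align}\label{rec}
a_{k+1}\le a_k+h(2A+\|w_k\|)\,o_k+\tfrac12A^2h^2+\eta_k.
\end{align}
As a consequence, $\|\psi^v-\zeta^v\|_0\le Ch^{1/2}$.
\end{lem}
\begin{proof}
By \eqref{scheme},
\begin{align*}
a_k&\ge\tfrac12\|\chi(t_k)-z_k\|^2-h\LL w_k,\chi(t_k)-z_k\RR,\\
a_{k+1}&\le\tfrac12\|\chi(t_{k+1})-z_k\|^2-h\LL v_k,\chi(t_{k+1})-z_k\RR+\tfrac12A^2h^2.
\end{align*}
Subtracting, we obtain
$$a_{k+1}-a_k\le\eta_k+\tfrac12A^2h^2+\int_{t_k}^{t_{k+1}}\big(\LL v,\chi-\chi(t_{k+1})\RR+\LL w_k,\chi(t_k)-\chi\RR\big)\ud t,$$
which implies \eqref{rec}.

For $\chi=\psi^v$, we have $\eta_k\le0$ because $w_k\in\partial F(z_k)$ and $\partial F$ is monotone. Moreover, $h\sum_ko_k^2\le h^2\int_0^T\|\chi'\|^2\ud t\le Ch^2$. The Cauchy--Schwarz inequality and Lemma \ref{FDcoer} give $\max_ka_k\le Ch$. Both paths oscillate by at most $Ch^{1/2}$ on each step, and the last claim follows.
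\end{proof}

\section{Convergence analysis}\label{Sec3}
In this section, we estimate the error between Problems I and II uniformly over bounded controls. The only relation assumed between $V_n$ and $F$ is static. For $s\in(0,1]$ and $R>0$, let $\delta_n(s,R)$ be the smallest $\delta\ge\epsilon_n$ such that for all $h\in[s,1]$,
\begin{gather}
f_n(y,h)\le F_h(y)+\delta\qquad\forall~y\in H_n\cap B_R,\label{low}\\
\epsilon_n\ln\int_{B_R}e^{F_h/\epsilon_n}\,\ud m_n\le\delta.\label{up}
\end{gather}

\begin{assum}\label{A2}
For all $s\in(0,1]$ and $R>0$, we have $\delta_n(s,R)\to0$ as $n\to\infty$.
\end{assum}

These are forms of the static lower and upper bounds that do not require compact level sets. We first show that they make $Q_y$ concentrate at one step of the scheme.

\begin{lem}\label{prox}
Let $x\in D(F)$ and $R_1\ge\|x\|$. There are $R\ge R_1$ and $C$, depending only on $R_1$ and $F(x)$, such that if $h\le1$ and $\delta_n(h^6,R)\le h^4$, then
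$$\Big(\int\|\xi-J_hy\|^2Q_y(\ud\xi)\Big)^{1/2}\le Ch^{5/2}+\dist(y,H_n)\qquad\forall~y\in B_{R_1}.$$
\end{lem}
\begin{proof}
By \eqref{proj} and the Lipschitz property of $J_h$, it suffices to consider $y\in H_n$. Put $z=J_hy$, $w=(y-z)/h$ and $c=F(x)+2R_1^2$. Then $hF(z)\le hF_h(y)\le c$, and $h^2\|w\|^2\le2c$ by \eqref{res}. Consider
$$G(\xi):=F_h(y)-\frac{\|\xi-y\|^2}{2h}+\frac{\|\xi-z\|^2}{4h}=F(z)+\LL w,\xi-z\RR-\frac{\|\xi-z\|^2}{4h}.$$
Since $hG(\xi)\le c+\sqrt{2c}\,\|\xi-z\|-\frac14\|\xi-z\|^2$, we can choose $R$ such that $G\le0$ outside $B_R$.

The affine function $F(z)+\LL w,\cdot-z\RR$ lies below $F$. Taking Moreau envelopes with parameter $h^6$ gives
$$G\le F_{h^6}+\tfrac12h^6\|w\|^2\le F_{h^6}+ch^4.$$
It follows from \eqref{low} and \eqref{up} that
$$\int e^{\frac{\|\xi-z\|^2}{4h\epsilon}}Q_y(\ud\xi)=e^{\frac{f_n(y,h)-F_h(y)}\epsilon}\int e^{G/\epsilon}\ud m_n\le e^{h^4/\epsilon}\big(1+e^{(1+c)h^4/\epsilon}\big).$$
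Since $\epsilon\le h^4$, the Jensen inequality yields $\int\|\xi-z\|^2Q_y(\ud\xi)\le4(3+c)h^5$.
\end{proof}

Let $Y^v$ denote the solution of $\ud Y+\partial V_n(Y)\ud t\ni v\,\ud t+\sqrt{2\epsilon}\,\ud W$ with $Y(0)=x_n$. The following locally uniform estimate is the core of the paper.

\begin{pro}\label{local}
Let $x\in D(F)$ and $A>0$. There are $R$ and $C$, depending only on $T$, $A$, $\|x\|$ and $F(x)$, with the following property. If $h=T/\ell\le1$ and
\begin{align}\label{small}
\delta_n(h^6,R)+\|x_n-x\|^2\le h^4,
\end{align}
then every control $v$ with $\|v(t)\|\le A$ satisfies
$$\E\big[1\wedge\|Y^v-\psi^v\|_0^2\big]\le Ch^{1/2}.$$
\end{pro}
\begin{proof}
We run the scheme \eqref{scheme} pathwise, so that $y_k$, $z_k$ and $w_k$ are known at time $t_k$. By Lemma \ref{FDcoer}, there is a deterministic $R_1\le C$ with $\|y_k\|\le R_1-1$ for all $k$. Take $R$ from Lemma \ref{prox}. Since $Q_{y_k}$ is carried by $H_n$ and $v_k\in H_n$, that lemma gives
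$$\dist(y_{k+1},H_n)=\dist(z_k,H_n)\le\dist(y_k,H_n)+Ch^{5/2}.$$
As $\dist(x,H_n)\le h^2$, we obtain $\dist(y_k,H_n)\le Ch^{3/2}$ for all $k$.

Let $\chi$ solve the same equation as $Y^v$, with an initial value of law $Q_x$ independent of $W$. By Lemma \ref{prox}, \eqref{res} and \eqref{mon2},
\begin{align}\label{init}
\E\|\chi(0)-x\|^2+\E\|\chi-Y^v\|_0^2\le Ch.
\end{align}
In view of Lemma \ref{onestep}, it remains to compare $\chi$ with $\zeta^v$.

\emph{Step 1: the coupling.} Let $y\in B_{R_1}$ be a random point known at time $t_k$, with $\dist(y,H_n)\le Ch^{3/2}$. Using additional independent randomness, sample $Z(t_k)$ from $Q_y$. Let $Z$ solve \eqref{Z} on $[t_k,t_{k+1}]$, driven by the same $W$ as $\chi$, and put
$$e_k(y)=\sup_{t\in[t_k,t_{k+1}]}\|Z(t)-J_hy\|.$$
Lemmas \ref{stat} and \ref{prox}, applied conditionally on the past, give
\begin{align}\label{ek}
\E\,e_k(y)^2\le Ch^3.
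\end{align}
On this interval, \eqref{mon1} and \eqref{mon2} hold with
\begin{align}\label{f}
D=\chi-Z,\qquad f=v-(y-Z)/h.
\end{align}
Indeed, they hold with $\Pi_nf$ in place of $f$, and $D$ takes values in $H_n$.

\emph{Step 2: the oscillation of $\chi$.} Let $g=F_h\mathbf 1_{B_{R_1}}$. Apply \eqref{BD} with $b=0$ conditionally on $\chi(0)$, then the entropy inequality in $\chi(0)$, and finally the invariance of $m_n$. This gives
$$\E\,g(\chi(t_k))\le\epsilon\ln\int e^{g/\epsilon}\ud m_n+\epsilon\KL(Q_x|m_n)+\frac{A^2T}4.$$
The first term is at most $2h^4$ by \eqref{up}. By \eqref{proj} and \eqref{low}, the second satisfies
$$\epsilon\KL(Q_x|m_n)\le f_n(x,h)\le F_h(\Pi_nx)+h^4+\tfrac12h^3\le F(x)+2.$$
Put $q_k=\|\chi(t_k)-J_h\chi(t_k)\|$ and $\Omega_k=\{\chi(t_k)\in B_{R_1}\}$. Then $\E[\mathbf 1_{\Omega_k}q_k^2]\le Ch$ by \eqref{res}.

On $\Omega_k$, use Step 1 with $y=\chi(t_k)$. We have $\|Z(t)-y\|\le q_k+e_k(y)$ on the whole step. Hence \eqref{mon2} and \eqref{f} give $o_k\le3q_k+3e_k(y)+Ah$, and therefore
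\begin{align}\label{osc}
\E[\mathbf 1_{\Omega_k}o_k^2]\le Ch.
\end{align}

\emph{Step 3: the defect of $\chi$.} Now use Step 1 with $y=y_k$, and write $e_k=e_k(y_k)$. In this case $f=v-w_k+(Z-z_k)/h$. By \eqref{mon2} and \eqref{step},
\begin{align}\label{dk}
d_k:=\sup_{t\in[t_k,t_{k+1}]}\|\chi(t)-z_k\|\le\|\chi(t_k)-y_k\|+Ch^{1/2}+3e_k.
\end{align}
Insert $D=(\chi-z_k)-(Z-z_k)$ into \eqref{mon1} and expand the squares and the inner product. Discarding the terms of favorable sign, we obtain
$$\eta_k\le3d_ke_k+\tfrac12e_k^2+h(A+\|w_k\|)e_k.$$
In particular,
\begin{align}\label{defect}
\eta_k\le C(e_k+e_k^2)\qquad\text{if }\|\chi(t_k)-y_k\|\le1.
\end{align}

\emph{Step 4: summation.} Let $\kappa$ be the first $k$ with $\|\chi(t_k)-y_k\|>1$, and let $\kappa=\ell$ if there is none. Then $\{k<\kappa\}\subseteq\Omega_k$. Sum \eqref{rec} and use \eqref{defect}, Lemma \ref{FDcoer} and the Cauchy--Schwarz inequality. This yields
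$$\E\max_{k\le\kappa}a_k\le\E a_0+C\Big(h\sum_{k<\ell}\E[\mathbf 1_{\Omega_k}o_k^2]\Big)^{1/2}+Ch+C\sum_{k<\ell}\E(e_k+e_k^2).$$
By \eqref{init}, \eqref{osc} and \eqref{ek}, the right-hand side is at most $Ch^{1/2}$. The definition of $\kappa$ gives $1\wedge\max_{k\le\ell}2a_k\le\max_{k\le\kappa}2a_k$. Finally, \eqref{dk} and \eqref{step} imply
$$\|\chi-\zeta^v\|_0^2\le C\Big(\max_{k\le\ell}a_k+h+\sum_{k<\ell}e_k^2\Big).$$
Thus $\E[1\wedge\|\chi-\zeta^v\|_0^2]\le Ch^{1/2}$, as required.
\end{proof}

We can now compare the minimums.

\begin{theo}\label{main}
Let $\Phi$ be bounded and Lipschitz on $\mathbf C([0,T];H)$.
\begin{itemize}
\item[(1)] Let $x\in D(F)$. There are $R$ and $C$, depending only on $T$, $L$, $\|b(0)\|$, $\|x\|$, $F(x)$, $\sup|\Phi|$ and $\operatorname{Lip}(\Phi)$, such that for every $h=T/\ell\le1$ satisfying \eqref{small},
$$|\Lambda_n(\Phi)-M_n(\Phi)|\le Ch^{1/4}.$$
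\item[(2)] If Assumption \ref{A2} holds and $x_n\to x\in\overline{D(F)}$, then $\Lambda_n(\Phi)\to M(\Phi)$.
\end{itemize}
\end{theo}
\begin{proof}
(1) Let $u$ be a control bounded by $A_\Phi$. Proposition \ref{facts}(2) and the Gronwall inequality give $\|\varphi^u\|_0\le C$. Put
$$\tau=T\wedge\inf\{t:\|X^{n,u}(t)-\varphi^u(t)\|\ge1\},\qquad v=u+b(X^{n,u})\mathbf 1_{[0,\tau)}.$$
Then $v$ is a control bounded by a constant $A$ with the stated dependence, and $X^{n,u}=Y^v$ on $[0,\tau]$. Applying \eqref{mon2} to $\psi^v-\varphi^u$, we get for $t\le\tau$,
$$\|X^{n,u}(t)-\varphi^u(t)\|\le\|Y^v-\psi^v\|_0+L\int_0^t\|X^{n,u}-\varphi^u\|\,\ud r.$$
Hence $1\wedge\|X^{n,u}-\varphi^u\|_0\le e^{LT}(1\wedge\|Y^v-\psi^v\|_0)$. Proposition \ref{local} then gives
$$\E|\Phi(X^{n,u})-\Phi(\varphi^u)|\le Ch^{1/4},$$
uniformly in $u$. Every realization of $u$ is admissible in \eqref{Mn}, so Lemma \ref{coer} yields $\Lambda_n(\Phi)\ge M_n(\Phi)-Ch^{1/4}$. Every deterministic $u$ is admissible in \eqref{BD}, which yields the opposite bound.

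(2) For $x\in D(F)$, apply (1) and Lemma \ref{coer}, letting $n\to\infty$ and then $h\to0$.

For general $x$, take $x'\in D(F)$. Lemma \ref{prox} gives $\limsup_n\dist(J_hx',D(V_n))\le Ch^{5/2}$ for every $h\le1$. Since $J_hx'\to x'$, there are $x_n'\in D(V_n)$ with $x_n'\to x'$. By \eqref{mon2}, both $\Lambda_n(\Phi)$ and $M(\Phi)$ are Lipschitz functions of the initial value, with constant $e^{LT}\operatorname{Lip}(\Phi)$. It remains to let $x'\to x$.
\end{proof}

Recall that a rate function is \emph{good} if its level sets are compact. All LDPs below have speed $1/\epsilon_n$. If $S_T$ is good, the convergence $\Lambda_n(\Phi)\to M(\Phi)$ for bounded Lipschitz $\Phi$ implies the LDP with rate function $S_T$; see \cite[Section 1.2]{DE}.

\begin{theo}\label{LDP}
Suppose that $\epsilon_n\to0$ and that $\{m_n\}$ satisfies the LDP on $H$ with the good rate function $F$. If $x_n\to x\in\overline{D(F)}$, then $\{X^n\}$ satisfies the LDP on $\mathbf C([0,T];H)$ with the good rate function $S_T$.
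\end{theo}
\begin{proof}
Write $B(z,r)$ for open balls. The convexity of $F$ required in Assumption \ref{A1} is automatic here, because the Pr\'ekopa inequality gives $m_n(B(\frac{z+z'}2,r))^2\ge m_n(B(z,r))\,m_n(B(z',r))$.

We verify Assumption \ref{A2}. Let $K=\sup_{B_R}F_s<\infty$. The Varadhan lemma for the bounded continuous function $F_s\wedge K\le F$ gives \eqref{up} with $\delta\to0$. Next, for every $r>0$ and all large $n$,
$$\epsilon_n\ln m_n(B(z,r))\ge-F(z)-r\qquad\text{whenever }F(z)\le K.$$
Otherwise, a convergent sequence of counterexamples would contradict the large deviations lower bound for the ball of radius $r/2$ around its limit. For $y\in B_R$ and $h\in[s,1]$, we take $z=J_hy$ and obtain
$$f_n(y,h)\le F(z)+r+\frac{(\|y-z\|+r)^2}{2h}\le F_h(y)+r+\frac{r\sqrt{2K}+r^2}s.$$
This proves \eqref{low} with $\delta\to0$.

It remains to show that $S_T$ is good. Let $u_j\to u$ weakly in $\mathbf L^2(0,T;H)$, and put $\varphi_j=\varphi^{u_j}$. By Proposition \ref{facts}(2),
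\begin{align}\label{apriori}
\{\varphi_j\}\text{ is bounded and equicontinuous},\qquad\int_0^Tt\|\varphi_j'\|^2\ud t+\sup_{t>0}tF(\varphi_j(t))\le C.
\end{align}
The equicontinuity is clear for $x\in D(F)$, and follows for general $x$ by approximation and \eqref{mon2}. Since $F$ is good, a subsequence converges uniformly to some $\varphi$. The functions $u_j+b(\varphi_j)-\varphi_j'\in\partial F(\varphi_j)$ converge weakly in $\mathbf L^2(t_0,T;H)$ for every $t_0>0$. The graph of a maximal monotone operator is strongly-weakly closed, so $\varphi=\varphi^u$. Thus the level sets of $S_T$ are compact, and Theorem \ref{main}(2) completes the proof.
\end{proof}

\section{Large deviations of log gases and interfaces}\label{Sec4}
In this section, we apply the above results to the two models of Section \ref{Sec1}.

\subsection{Dyson Brownian motion at all temperatures}
Let $\{\beta_n\}$ be positive numbers such that
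$$\alpha_n:=\frac2{2+n\beta_n}\longrightarrow\alpha\in[0,1].$$
Fixed $\beta$ corresponds to $\alpha=0$, and high temperature to $0<\alpha<1$. For a Lipschitz function $g:\R\to\R$, consider the ordered particles
\begin{align}\label{DBM}
\ud X_i=g(X_i)\,\ud t+\frac{2(1-\alpha_n)}n\sum_{j\ne i}\frac{\ud t}{X_i-X_j}+\sqrt{2\alpha_n}\,\ud B_i,\qquad i=1,\dots,n,
\end{align}
where the $B_i$ are independent Brownian motions.

Let $H=\mathbf L^2(0,1)$, and identify $\R^n$ with the space $H_n$ of functions that are constant on the cells $((i-1)/n,i/n]$. We identify a probability measure on $\R$ with its quantile function. The Wasserstein distances $W_1$ and $W_2$ then become the $\mathbf L^1$- and $\mathbf L^2$-distances, and an ordered vector becomes its empirical measure. Put
$$\Sigma_n(\xi)=\frac1{n^2}\sum_{i\ne j}\ln|\xi_i-\xi_j|,\qquad V_n(\xi)=\frac12\|\xi\|^2-(1-\alpha_n)\Sigma_n(\xi)$$
for $\xi_1<\dots<\xi_n$, and $V_n=\infty$ elsewhere. By \cite{CL}, the system \eqref{DBM} is \eqref{SDE} with $\epsilon_n=\alpha_n/n$ and $b(\xi)=\xi+g\circ\xi$.

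For $\mu$ with finite second moment, let $\Ent(\mu)=\int\rho\ln\rho$ if $\mu$ has density $\rho$, and $\Ent(\mu)=\infty$ otherwise. Let $\Sigma(\mu)=\iint\ln|r-r'|\,\mu(\ud r)\mu(\ud r')$, and define
$$\cE=\alpha\Ent-(1-\alpha)\Sigma,\qquad c_\alpha=\inf\big(\cE+\tfrac12\|\cdot\|^2\big),\qquad F=\cE+\tfrac12\|\cdot\|^2-c_\alpha.$$
A term with coefficient zero is omitted, and $\cE=\infty$ outside the cone of nondecreasing functions. It is standard that $\cE$ is convex on $H$, which is displacement convexity \cite{Mc}, and lower semicontinuous for $W_1$. We also have
\begin{align}\label{crude}
\Ent(\mu)\ge-\ln2-\|\mu\|,\qquad\Sigma(\mu)\le2\|\mu\|,\qquad F(\mu)\ge\tfrac14\|\mu\|^2-C.
\end{align}
The level sets of $F$ are not compact in $H$, so we verify Assumption \ref{A2} directly.

\begin{lem}\label{gas}
Assumption \ref{A2} holds for the above $V_n$ and $F$.
\end{lem}
\begin{proof}
For $\sigma\in(0,1)$, let $\mu^\sigma$ be the convolution of $\mu$ with the centered Gaussian law of variance $\sigma^2$. For $\tau\ge0$, the Fourier transform $\hat\mu$ gives the representation
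$$\Sigma^\tau(\mu):=\frac12\iint\ln\big((r-r')^2+\tau^2\big)\,\ud\mu\,\ud\mu=\int_0^\infty\big(e^{-p}-e^{-\tau p}|\hat\mu(p)|^2\big)\frac{\ud p}p.$$
Since $e^{-\sigma^2p^2}-e^{-\sigma^2p}\le\sigma^2p\,\mathbf 1_{\{p\le1\}}$, it follows that
\begin{align}\label{smooth}
\Sigma(\mu)\le\Sigma(\mu^\sigma),\qquad\Sigma^{\sigma^2}(\mu)\le\Sigma(\mu^\sigma)+\sigma^2.
\end{align}
Moreover, $\|\mu^\sigma-\mu\|\le\sigma$, $\Ent(\mu^\sigma)\le\Ent(\mu)$, and $|\Ent(\mu^\sigma)|+|\Sigma(\mu^\sigma)|\le C_\sigma(1+\|\mu\|)$. Let $\tilde m_n=n!\,e^{-V_n/\epsilon}\ud\xi_1\cdots\ud\xi_n$, and denote its total mass by $\mathcal Z_n$. Below, $o(1)$ refers to $n\to\infty$ with $\sigma$ fixed.

\emph{Step 1: a trial law.} Let $F(\mu)\le K$ and $y\in H_n\cap B_R$. All estimates in this step are uniform in such $\mu$ and $y$. Let $q$ be the quantile function of $\mu^\sigma$, and put $k=\lceil n^{3/4}\rceil$. Split $\{1,\dots,n\}$ into $k$ singletons at each end and one middle block. For each block $B$, draw $|B|$ independent uniform points in the union $I_B$ of its cells. Apply $q$ to all points and sort them. Call the resulting vector $\xi$ and its law $P$.

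The density of $P$ at $\xi$ is $\prod_B|B|!\,(n/|B|)^{|B|}$ times the product of the values of the density of $\mu^\sigma$ at the $\xi_i$. By $n^n/n!\le e^n$ and $j!\le ej(j/e)^j$,
$$\KL(P\,|\,n!\,\ud\xi)\le n\Ent(\mu^\sigma)+\sum_B(1+\ln|B|)=n\Ent(\mu^\sigma)+O(n^{3/4}).$$
Next, $\E\|\xi\|^2=\|q\|^2$, and
$$\Sigma(\mu^\sigma)-\E\Sigma_n(\xi)=\sum_B\frac1{|B|}\iint_{I_B\times I_B}\ln|q(r)-q(r')|\,\ud r\,\ud r'\le\frac{2\|q\|}n.$$
Hence
\begin{align}\label{trial1}
\epsilon\KL(P|\tilde m_n)\le F(\mu)+c_\alpha+\sigma^2+o(1).
\end{align}

For a singleton $B$, we have $\E\int_{I_B}|\xi-y|^2=\int_{I_B}|q-y|^2$, because $y$ is constant on $I_B$. On the middle block, monotonicity gives $|q|\le\|q\|\sqrt{n/k}\le Cn^{1/8}$. For $j$ independent samples in an interval of length $D$, the expected $W_1$-error of the empirical measure is at most $Dj^{-1/2}$. Thus $\E\int_{I_B}|\xi-q|^2\le Cn^{-1/4}$ for the middle block, and
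\begin{align}\label{trial2}
\E\|\xi-y\|^2\le\|\mu-y\|^2+C\sigma+o(1).
\end{align}
The Gibbs variational inequality and \eqref{trial1} give $\liminf_n\epsilon\ln\mathcal Z_n\ge-c_\alpha$. Taking $\mu=J_hy$ and using \eqref{trial2} as well, we get
\begin{align}\label{trial3}
f_n(y,h)-\epsilon\ln\mathcal Z_n\le F_h(y)+c_\alpha+C\sigma/s+o(1),
\end{align}
uniformly in $h\in[s,1]$ and $y\in H_n\cap B_R$.

\emph{Step 2: an exponential moment.} For an ordered vector $\xi$, let $\rho_\xi$ be its histogram with bins $[j\sigma^3,(j+1)\sigma^3)$, $j\in\mathbb Z$. Put $\tilde\xi=(\rho_\xi)^\sigma$, so that $\|\xi-\tilde\xi\|\le2\sigma$. The kernel of $\Sigma^{\sigma^2}$ has Lipschitz constant $1/(2\sigma^2)$. Hence \eqref{smooth} gives
$$\Sigma_n(\xi)\le\Sigma^{\sigma^2}(\xi)+o(1)\le\Sigma^{\sigma^2}(\rho_\xi)+\sigma+o(1)\le\Sigma(\tilde\xi)+2\sigma+o(1).$$
Using $\alpha_n\to\alpha$ and \eqref{crude}, we find for large $n$ and all $\xi$ that
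\begin{align*}
V_n(\xi)+\alpha_n\Ent(\rho_\xi)&\ge F(\tilde\xi)+c_\alpha-C\sigma(1+\|\xi\|)\\
&\ge(1-\sigma)F(\tilde\xi)+c_\alpha+\frac\sigma8\|\xi\|^2-C'\sigma,
\end{align*}
with absolute constants $C$ and $C'$.

The integral of $e^{n\Ent(\rho_\xi)}$ over the vectors of $\R^n$ with prescribed occupation numbers $(n_j)$ equals $n!\prod_j(n_j/n)^{n_j}/n_j!$, which is at most $1$. If $r_j$ denotes the distance of the $j$th bin from $0$, then
$$\int_{\R^n}e^{n\Ent(\rho_\xi)-\sigma n\|\xi\|^2/8}\,\ud\xi\le\prod_{j\in\mathbb Z}\sum_{i=0}^ne^{-\sigma ir_j^2/8}\le C_\sigma(n+1)^2.$$
Since $\alpha_n/\epsilon=n\le1/\epsilon$, we conclude that
\begin{align}\label{expmom}
\epsilon\ln\int e^{(1-\sigma)F(\tilde\xi)/\epsilon}\,\tilde m_n(\ud\xi)\le-c_\alpha+C'\sigma+o(1).
\end{align}
As $F\ge0$ and $\sigma$ is arbitrary, this and Step 1 give $\epsilon\ln\mathcal Z_n\to-c_\alpha$. Now \eqref{low} follows from \eqref{trial3}. Finally, on $B_R$ we have
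$$F_s(\xi)\le(1-\sigma)F(\tilde\xi)+2\sigma^2/s+\sigma\sup_{B_R}F_s,$$
so \eqref{up} follows from \eqref{expmom}.
\end{proof}

To identify the action, we need the subdifferential of $\cE$. For a function $\theta$ on $\R$, write $\Delta\theta(r,r')=\frac{\theta(r)-\theta(r')}{r-r'}$, and put
$$\mathcal A(\mu,\theta)=\alpha\int\theta'\,\ud\mu+(1-\alpha)\iint\Delta\theta\,\ud\mu\,\ud\mu.$$

\begin{lem}\label{subdiff}
Let $q\in D(\cE)$ be the quantile function of $\mu$. Then $w\in\partial\cE(q)$ if and only if
\begin{align}\label{weak}
\LL w,\theta\circ q\RR=-\mathcal A(\mu,\theta)\qquad\forall~\theta\in\mathbf C_c^\infty(\R).
\end{align}
There is at most one such $w$.
\end{lem}
\begin{proof}
The measure $\mu$ has no atoms. Hence the functions $\theta\circ q$ are dense in $H$, which gives uniqueness. Moreover, every element of $D(\cE)$ has the form $\Theta\circ q$ with $\Theta$ nondecreasing. The change of variables formula \cite{Mc} gives
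\begin{align}\label{change}
\cE(\Theta\circ q)-\cE(q)=-\alpha\int\ln\Theta'\,\ud\mu-(1-\alpha)\iint\ln\Delta\Theta\,\ud\mu\,\ud\mu,
\end{align}
where $\Theta'$ is the a.e. derivative. If $w\in\partial\cE(q)$, take $\Theta=\mathrm{id}+\tau\theta$ and differentiate at $\tau=0$ to obtain \eqref{weak}.

Conversely, assume \eqref{weak}. By a cutoff, it extends to smooth $\theta$ with bounded derivative. Truncating and mollifying $\Theta$, we find such nondecreasing functions $\Theta_j$ that converge to $\Theta$ in $\mathbf L^2(\mu)$ and $\mu$-a.e. If $\alpha>0$, then $\mu$ has a density, and we can also arrange that $\Theta_j'\to\Theta'$ $\mu$-a.e. Take $\theta=\Theta_j-\mathrm{id}$. The Fatou lemma gives
$$\LL w,\Theta\circ q-q\RR\le\alpha\int(1-\Theta')\,\ud\mu+(1-\alpha)\iint(1-\Delta\Theta)\,\ud\mu\,\ud\mu.$$
Since $1-r\le-\ln r$, the right-hand side is bounded by \eqref{change}. Thus $w\in\partial\cE(q)$.
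\end{proof}

Consequently, \eqref{ST} takes the Dawson--G\"artner form. Let $(\mu_t)$ be a $W_2$-continuous curve with the prescribed initial value. Suppose that it is locally $\mathbf H^1$ on $(0,T]$, has finite energy $\cE$ there, and satisfies
$$\frac{\ud}{\ud t}\int\theta\,\ud\mu_t=\mathcal A(\mu_t,\theta')+\int(g+\gamma_t)\,\theta'\,\ud\mu_t\qquad\text{whenever }\theta'\in\mathbf C_c^\infty(\R),$$
for some $\gamma\in\mathbf L^2(\ud\mu_t\ud t)$. Then $S_T(\mu)=\frac14\int_0^T\!\int\gamma_t^2\,\ud\mu_t\,\ud t$. On all other curves $S_T=\infty$.

\begin{theo}\label{Dyson}
Let $\alpha_n\to\alpha\in[0,1]$, and suppose that the initial empirical measures of \eqref{DBM} are deterministic and converge in $W_2$. Then the empirical measure processes satisfy the LDP in the space of $W_1$-continuous curves with the uniform metric, with speed $n+\beta_nn^2/2$ and the good rate function $S_T$.
\end{theo}
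\begin{proof}
Gaussian smoothing shows that $\overline{D(F)}$ contains all measures with finite second moment. A Lipschitz functional on $\mathbf C([0,T];\mathbf L^1(0,1))$ is also Lipschitz on $\mathbf C([0,T];H)$. By Lemma \ref{gas} and Theorem \ref{main}(2), it only remains to prove that $S_T$ is good in the former space.

Let $u_j\to u$ weakly and $\varphi_j=\varphi^{u_j}$. Sets of monotone functions that are bounded in $H$ are relatively compact in $\mathbf L^1(0,1)$. By \eqref{apriori}, a subsequence of $\{\varphi_j\}$ converges in $\mathbf C([0,T];\mathbf L^1(0,1))$ to some $\varphi$. By lower semicontinuity, $\varphi$ is continuous in $H$, is locally $\mathbf H^1$ on $(0,T]$, and has finite energy for $t>0$.

The functions $w_j=u_j+g\circ\varphi_j-\varphi_j'\in\partial\cE(\varphi_j)$ converge weakly in $\mathbf L^2(t_0,T;H)$ to $w=u+g\circ\varphi-\varphi'$, for every $t_0>0$. For $\theta\in\mathbf C_c^\infty(\R)$, we have $\theta\circ\varphi_j\to\theta\circ\varphi$ in $H$ and $\mathcal A(\varphi_j,\theta)\to\mathcal A(\varphi,\theta)$, uniformly in time. Thus \eqref{weak} passes to the limit for a.e. $t$, first for a countable dense family of $\theta$ and then for all $\theta$. Lemma \ref{subdiff} gives $\varphi=\varphi^u$, so the level sets are compact.
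\end{proof}

\subsection{Full-rank Bessel functions}
Let $\mathcal B_\beta(a,\xi)$, $a,\xi\in\R^n$, be the multivariate Bessel function of type $A$ with multiplicity $\beta/2$. For $\beta=1,2$, it is the average of $\exp\operatorname{tr}(\operatorname{diag}(a)O\operatorname{diag}(\xi)O^*)$ over orthogonal or unitary matrices $O$. Put
$$I_n(a,\xi)=\epsilon_n\ln\mathcal B_{\beta_n}(a,\xi/\alpha_n).$$
We use two facts that hold for all $\beta>0$. First, $\mathcal B_\beta(a,\cdot)$ is the Laplace transform of a probability measure on the convex hull of the permutations of $a$ \cite{Ro2}. Hence $I_n(a,\cdot)$ is $\|a\|$-Lipschitz and vanishes at $0$. Second, if $g=0$ and $X^n(0)=a$, then $X^n(\frac12)$ has the density
\begin{align}\label{kernel}
\exp\Big(\frac{I_n(a,\xi)-\frac12\|a\|^2}{\epsilon_n}\Big)
\end{align}
with respect to $m_n$ \cite{Ro1,De}.

Let $\mathcal I_\alpha(\mu)=\|\partial\cE(\mu)\|^2$, with the value $\infty$ if $\partial\cE(\mu)$ is empty. By Lemma \ref{subdiff}, for a regular density $\rho$,
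$$\mathcal I_\alpha(\rho)=\int\Big(\alpha\frac{\rho'(r)}{\rho(r)}-2(1-\alpha)\,\mathrm{p.v.}\!\int\frac{\rho(r')}{r-r'}\,\ud r'\Big)^2\rho(r)\,\ud r.$$

\begin{cor}\label{Bessel}
Let $\alpha_n\to\alpha\in[0,1]$, and let the ordered vectors $a_n,\bar a_n\in\R^n$ converge in $W_2$ to $\mu$ and $\nu$. Then $I_n(a_n,\bar a_n)$ converges to a limit that depends only on $\alpha$, $\mu$ and $\nu$. If $\mu,\nu\in D(\cE)$, this limit equals
$$\frac12\Big(\|\mu\|^2+\|\nu\|^2+\cE(\mu)+\cE(\nu)-\inf_{\substack{\varphi(0)=\mu,\\\varphi(1)=\nu}}\int_0^1\Big(\|\varphi'\|^2+\frac14\mathcal I_\alpha(\varphi)\Big)\ud t\Big)-c_\alpha,$$
where $\varphi$ ranges over $\mathbf H^1(0,1;H)$.
\end{cor}
\begin{proof}
By the Lipschitz property, we may assume that $\nu\in D(\cE)$. Take $g=0$, $T=\frac12$ and $x=\mu$. The function $I(\xi)=\inf\{S_T(\varphi):\varphi(T)=\xi\}$ is lower semicontinuous by Theorem \ref{Dyson}. Put $p_h=\|\cdot-\nu\|^2/(2h)$. Theorem \ref{main}(2), applied to $p_h(\varphi(T))\wedge K$ with $K>\inf(I+p_h)$, gives
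$$\lambda_n(h):=-\epsilon\ln\E\,e^{-p_h(X^n(T))/\epsilon}\longrightarrow\inf(I+p_h).$$

We also have $f_n(\nu,h)\to F_h(\nu)$ for $h\le1$. The upper bound follows from \eqref{low} and \eqref{proj}. For the lower bound, choose $R$ such that $p_h\ge F_h(\nu)$ outside $B_R$. On $B_R$, use $p_h\ge F_{h+s}(\nu)-F_s$ together with \eqref{up}, and let $s\to0$.

Put $G_n=\frac12\|a_n\|^2-I_n(a_n,\bar a_n)$. Since $|I_n(a_n,\xi)-I_n(a_n,\bar a_n)|\le\frac12p_h(\xi)+Ch+o(1)$, the formula \eqref{kernel} yields
$$G_n+f_n(\nu,2h)-Ch-o(1)\le\lambda_n(h)\le G_n+f_n(\nu,h/2)+Ch+o(1).$$
Letting $n\to\infty$ and then $h\to0$, we obtain $G_n\to I(\nu)-F(\nu)$.

If $\mu\in D(\cE)$, the chain rule in Proposition \ref{facts}(2) gives, for curves from $\mu$ to $\nu$,
$$S_T(\varphi)=\frac14\int_0^{1/2}\big(\|\varphi'\|^2+\mathcal I_\alpha(\varphi)\big)\ud t+\frac12\big(\cE(\nu)-\cE(\mu)\big).$$
Rescaling time to $[0,1]$ proves the formula.
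\end{proof}

For $\alpha=0$, we have $c_0=\frac34$ and $\frac14\mathcal I_0(\rho)=\frac{\pi^2}3\int\rho^3$, so Corollary \ref{Bessel} reduces to the formula of \cite{Ma,GZ}. For $\alpha>0$, entropy and Fisher information enter at leading order.

\subsection{Interfaces with degenerate convex potentials}
Let $d\ge2$, and let $U:\R\to[0,\infty)$ be even and convex, with $U(0)=0$ and $U(r)\ge cr^2-C$ for some $c>0$. Thus $U$ may have flat pieces and corners, and it may grow arbitrarily fast. On the box $\{1,\dots,n\}^d$ with free boundary conditions, consider
$$\ud\phi_i=-\sum_{j\sim i}U'(\phi_i-\phi_j)\,\ud t+\sqrt2\,\ud B_i,$$
understood as an inclusion if $U$ is not differentiable. Let $X^n(t)$ be the step function on $(0,1)^d$ with values $n^{-1}\phi_i(n^2t)$, with its mean subtracted.

Let $H$ be the space of mean zero functions in $\mathbf L^2((0,1)^d)$, and let $H_n$ be its subspace of step functions. Then $X^n$ solves \eqref{SDE} with
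$$b=0,\qquad\epsilon_n=n^{-d},\qquad V_n(\xi)=n^{-d}\sum_{\{i,j\}:\,i\sim j}U\big(n(\xi_i-\xi_j)\big).$$

We take the static LDP from Sheffield \cite[Chapter 7]{Sh}. It states that, with $\mathfrak s$ the surface tension of $U$, the measures $m_n$ satisfy the LDP on $H$ with the good rate function
$$F(\xi)=\int_{(0,1)^d}\big(\mathfrak s(\nabla\xi)-\mathfrak s(0)\big)$$
for $\xi\in\mathbf H^1((0,1)^d)$, and $F=\infty$ otherwise. The result is formulated there for piecewise linear interpolations and Orlicz norms, and our growth condition allows the $\mathbf L^2$-norm. The two interpolations are exponentially equivalent: their squared distance is at most $Cn^{-2}(1+V_n)$, and $V_n(\xi/2)\le V_n(\xi)/2$ gives $\int e^{V_n/(2\epsilon_n)}\ud m_n\le2^{n^d}$. Theorem \ref{LDP} therefore applies.

\begin{cor}\label{interface}
If the deterministic initial values $X^n(0)$ converge in $H$ to $x\in\overline{D(F)}$, then $\{X^n\}$ satisfies the LDP on $\mathbf C([0,T];H)$ with speed $n^d$ and the good rate function $S_T$. In particular, $X^n$ converges in probability to the unique zero of $S_T$, which is the solution of $\varphi'+\partial F(\varphi)\ni0$ with $\varphi(0)=x$.
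\end{cor}

\section{Conclusions and future work}\label{Sec5}
We have shown that for diffusions with a convex potential and a Lipschitz drift, the static rate function determines the F-W action functional, however fast the dimension grows. The contribution has two parts.
\begin{itemize}
\item[(1)] The dynamical LDP is reduced to the static estimates \eqref{low} and \eqref{up}. This gives matching upper and lower bounds for Dyson Brownian motion at all temperatures and for interfaces without uniform convexity.
\item[(2)] The comparison of minimums through equi-coerciveness and locally uniform errors, developed in \cite{HJS} for numerical schemes, is carried over to scaling limits. The consistency estimate for the drift is replaced by a coupling with one stationary diffusion on each time step.
\end{itemize}

Several questions remain. We do not expect the exponents in Theorem \ref{main}(1) to be optimal, and we have not extracted convergence orders in Section \ref{Sec4}. In addition, the coupling uses that the noise is additive and that the drift is monotone up to a Lipschitz term. Models with a state dependent mobility, and Coulomb gases in dimension two or higher, are therefore not covered.

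\begin{thebibliography}{99}
\bibitem{ABB} L. Ambrosio, A. Baradat and Y. Brenier, $\Gamma$-convergence for a class of action functionals induced by gradients of convex functions, \emph{Rend. Lincei Mat. Appl.} 32 (2021).
\bibitem{ASZ} L. Ambrosio, G. Savar\'e and L. Zambotti, Existence and stability for Fokker--Planck equations with log-concave reference measure, \emph{Probab. Theory Related Fields} 145 (2009).
\bibitem{BCG} F. Benaych-Georges, C. Cuenca and V. Gorin, Matrix addition and the Dunkl transform at high temperature, \emph{Comm. Math. Phys.} 394 (2022).
\bibitem{BD} M. Bou\'e and P. Dupuis, A variational representation for certain functionals of Brownian motion, \emph{Ann. Probab.} 26 (1998).
\bibitem{Br} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.
\bibitem{CDG} T. Cabanal-Duvillard and A. Guionnet, Large deviations upper bounds for the laws of matrix-valued processes and non-commutative entropies, \emph{Ann. Probab.} 29 (2001).
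\bibitem{Ce} E. C\'epa, Probl\`eme de Skorohod multivoque, \emph{Ann. Probab.} 26 (1998).
\bibitem{CL} E. C\'epa and D. L\'epingle, Diffusing particles with electrostatic repulsion, \emph{Probab. Theory Related Fields} 107 (1997).
\bibitem{Da} P. Dario, Hydrodynamic limit for a class of degenerate convex $\nabla\varphi$-interface models, arXiv preprint, 2023.
\bibitem{DG} D. A. Dawson and J. G\"artner, Large deviations from the McKean--Vlasov limit for weakly interacting diffusions, \emph{Stochastics} 20 (1987).
\bibitem{De} N. Demni, Radial Dunkl processes: existence, uniqueness and hitting time, \emph{C. R. Math. Acad. Sci. Paris} 347 (2009).
\bibitem{DV} M. D. Donsker and S. R. S. Varadhan, Large deviations from a hydrodynamic scaling limit, \emph{Comm. Pure Appl. Math.} 42 (1989).
\bibitem{DE} P. Dupuis and R. S. Ellis, \emph{A Weak Convergence Approach to the Theory of Large Deviations}, Wiley, 1997.
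\bibitem{Fa} M. Fathi, A gradient flow approach to large deviations for diffusion processes, \emph{J. Math. Pures Appl.} 106 (2016).
\bibitem{Fo} J. Fontbona, Uniqueness for a weak nonlinear evolution equation and large deviations for diffusing particles with electrostatic repulsion, \emph{Stochastic Process. Appl.} 112 (2004).
\bibitem{FN} T. Funaki and T. Nishikawa, Large deviations for the Ginzburg--Landau $\nabla\phi$ interface model, \emph{Probab. Theory Related Fields} 120 (2001).
\bibitem{FS} T. Funaki and H. Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, \emph{Comm. Math. Phys.} 185 (1997).
\bibitem{GH} A. Guionnet and J. Huang, Large deviations asymptotics of rectangular spherical integral, arXiv:2106.07146.
\bibitem{GZ} A. Guionnet and O. Zeitouni, Large deviations asymptotics for spherical integrals, \emph{J. Funct. Anal.} 188 (2002); addendum, ibid. 216 (2004).
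\bibitem{HJS} J. Hong, D. Jin and D. Sheng, Convergence analysis for minimum action methods coupled with a finite difference method, arXiv preprint, 2021.
\bibitem{HM} J. Huang and C. McSwiggen, Asymptotics of generalized Bessel functions and weight multiplicities via large deviations of radial Dunkl processes, arXiv:2305.04131.
\bibitem{Jin} D. Jin, First-order convergence of finite-difference approximations to the minimum action for diffusions with multiplicative noise, arXiv:2611.19414.
\bibitem{LST} Y. T. Lee, R. Shen and K. Tian, Structured logconcave sampling with a restricted Gaussian oracle, \emph{Proc. COLT}, 2021.
\bibitem{LZ} T. J. Lyons and W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, \emph{Ast\'erisque} 157--158 (1988).
\bibitem{MM} A. Maillard and J.-C. Mourrat, Efficient computation of the asymptotics of extensive-rank HCIZ integrals, arXiv:2609.07771.
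\bibitem{Ma} A. Matytsin, On the large-$N$ limit of the Itzykson--Zuber integral, \emph{Nuclear Phys. B} 411 (1994).
\bibitem{Mc} R. J. McCann, A convexity principle for interacting gases, \emph{Adv. Math.} 128 (1997).
\bibitem{MP} P. Mergny and M. Potters, Rank one HCIZ at high temperature: interpolating between classical and free convolutions, \emph{SciPost Phys.} 12 (2022).
\bibitem{PR} E. Pardoux and A. R\u a\c scanu, \emph{Stochastic Differential Equations, Backward SDEs, Partial Differential Equations}, Springer, 2014.
\bibitem{Ro1} M. R\"osler, Generalized Hermite polynomials and the heat equation for Dunkl operators, \emph{Comm. Math. Phys.} 192 (1998).
\bibitem{Ro2} M. R\"osler, Positivity of Dunkl's intertwining operator, \emph{Duke Math. J.} 98 (1999).
\bibitem{Sh} S. Sheffield, \emph{Random Surfaces}, Ast\'erisque 304, 2005.
\end{thebibliography}

\end{document}
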